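\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\A}{{\mathbb A}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
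\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf Stable rectifiability of embedded affine spaces\\ in codimension at least three}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, over a field of characteristic $0$, every closed embedding of $\A^d$ in $\A^n$ with $n\geq d+3$ becomes equivalent to a linear embedding once its source and target are multiplied by the same affine space. This settles the stable form of the embedding problem in codimension at least $3$. Over the real numbers the bound on the codimension is optimal. The argument has three parts. We show that the embedded space and the ambient space always have a coordinate in common. We classify the minimal generating systems of a coordinate ideal in a Tate algebra. Finally, we use this classification to patch rectifications of the members of a one-parameter family.
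\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
This paper concerns the embedding problem for affine spaces \cite{Kraft}. A closed embedding $f:\A^d\to\A^n$ over a field $k$ is \emph{rectifiable} if some automorphism of $\A^n$ transforms it into $z\mapsto(z,0)$, and the problem is to decide when this happens. Like the problem of recognizing affine space, it has a stable form; for hypersurfaces see \cite{MRSY}. Say that $f$ is \emph{stably rectifiable} if the cylinder
\[
f\times\id:\A^d\times\A^m\longrightarrow\A^n\times\A^m
\]
is rectifiable for some $m$. Algebraically, this means that the ideal of $f(\A^d)$ is generated by coordinates after new variables have been adjoined to the polynomial ring.

\begin{thmintro}[See Theorem \ref{thm:main} and Proposition \ref{prop:sharp}]
\label{thmintro:main}
Over a field of characteristic $0$, every closed embedding $\A^d\to\A^n$ with $n\geq d+3$ is stably rectifiable. Over $\mathbb R$ this fails when $n=d+2$, for every $d\geq1$.
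\end{thmintro}

We recall what is known in characteristic $0$. Lines in the plane are rectifiable by the theorem of Abhyankar--Moh and Suzuki \cite{AM,Suzuki}. Following work of Craighero and Jelonek \cite{Craighero,Jelonek}, Kaliman and Nori--Srinivas \cite{Kaliman,Srinivas} proved that any two embeddings of a smooth affine $d$-fold in $\A^n$ differ by an automorphism if $n\geq2d+2$. Fedorov has shown that this bound is optimal for general smooth affine varieties \cite{Fedorov}. For embeddings of $\A^d$ it is the best general bound we know of in the literature, even for stable rectifiability. It requires the codimension to grow with $d$, whereas Theorem \ref{thmintro:main} does not. In codimension $2$, Shastri realized every long knot by a real polynomial embedding \cite{Shastri}; see \cite{WW} for a study of such embeddings by means of $\A^1$-homotopy theory. In codimension $1$, non-rectifiable complex embeddings were recently found in all ambient dimensions $\geq4$ \cite{OpenAIa}.

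\begin{remintro}
Passing to a cylinder preserves the codimension of the embedding and the homotopy type of its complement. It should not be confused with replacing $f$ by $(f,0):\A^d\to\A^{n+m}$, which raises the codimension and eventually makes any embedding rectifiable. Theorem \ref{thmintro:main} implies, for instance, that $\A^n\setminus f(\A^d)$ is $\A^1$-weakly equivalent to $\A^{n-d}\setminus0$ (Corollary \ref{cor:complement}). We do not prove that $f$ itself is rectifiable. In codimension $1$ the two notions are known to differ \cite{OpenAIb}.
\end{remintro}

The bound $2d+2$ guarantees that a general projection $\A^n\to\A^{n-1}$ restricts to an embedding of $f(\A^d)$. In that case the last component of $f$ can be replaced by any function whatsoever. In smaller codimension the projection has double points, and the differences of the last component along them cannot be changed. We show that these differences can nevertheless be realized by a coordinate of $\A^d$.

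\begin{thmintro}[See Theorem \ref{thm:common}]
\label{thmintro:common}
Let $f:\A^d\to\A^n$ be a closed embedding over a field of characteristic $0$, with $d\geq1$ and $n\geq d+3$. There are automorphisms $\alpha$ of $\A^n$ and $\beta$ of $\A^d$ such that $\alpha f\beta$ has the form
\[
(z_1,\ldots,z_d)\longmapsto(F_1(z),\ldots,F_{n-1}(z),z_d).
\]
\end{thmintro}

\begin{remintro}
The proof writes a given polynomial as a sum of elements of two subalgebras, by studying chains of points that are identified alternately by one subalgebra and by the other. Such chains are the ``lightning bolts'' of approximation theory \cite{MOF}. Codimension $3$ makes them terminate, much as it makes Zeeman's sunny collapsing argument terminate in piecewise linear topology \cite{Zeeman}.
\end{remintro}

Section \ref{s:general} establishes the general position statements behind Theorem \ref{thmintro:common}, and Section \ref{s:common} contains its proof. The theorem turns $f$ into a family of embeddings $\A^{d-1}\to\A^{n-1}$ parameterized by a line. By induction on $d$, Theorem \ref{thmintro:main} is thereby reduced to showing that such a family is stably rectifiable when its generic and special members are. We do this in Section \ref{s:patching}, using the results on Tate algebras of Section \ref{s:tate}. Section \ref{s:real} treats complements and real knots.

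\section{Coordinate systems and general projections}
\label{s:general}
Here we fix terminology and put an embedding in general position with respect to a projection of the target and a projection of the source. Only Lemma \ref{lem:ideal} and Proposition \ref{prop:general} are used later. Throughout the paper $k$ is a field of characteristic $0$, and embeddings are closed.

\subsubsection*{Coordinate systems}
If $K$ is a ring, a \emph{coordinate system} of $K[x_1,\ldots,x_n]$ is an $n$-tuple that generates it as a $K$-algebra. An ideal is \emph{rectifiable of codimension $c$} if it is generated by $c$ members of a coordinate system. Two embeddings $f,g:\A^d\to\A^n$ are \emph{equivalent} if $g=\alpha f\beta$ for automorphisms $\alpha$ and $\beta$.

\begin{lem}
\label{lem:ideal}
An embedding $f:\A^d\to\A^n$ is rectifiable if and only if the ideal of its image is. In particular, rectifiability and stable rectifiability depend only on the equivalence class of $f$.
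\end{lem}

\begin{proof}
If the ideal is rectifiable, then in suitable coordinates $f=(\beta,0)$ with $\beta$ an automorphism of $\A^d$, and we may compose with $\beta^{-1}\times\id$. The converse is clear.
\end{proof}

\subsubsection*{Transversality for jets}
For the rest of this section, fix an embedding $f:\A^d\to\A^n$ with $d\geq2$ and $n\geq d+3$, and put $N=d+1$. A \emph{configuration} over a field $\Omega\supset k$ is a tuple $p=(p_i)$ of at most $2d$ distinct points of $\Omega^d$. Set
\[
J_p=\prod_i\Omega[z_1,\ldots,z_d]/\fm_{p_i}^{N+1}.
\]
A polynomial map $g:\A^d_\Omega\to\A^n_\Omega$ has a jet $j_p(g)\in J_p^n$. The next lemma is a version of the transversality theorem for flexible varieties \cite{AFKKZ}. We include a proof because we need a family defined over $k$.

\begin{lem}
\label{lem:jets}
There is an algebraic family $(\sigma_a)_{a\in\A^M}$ of automorphisms of $\A^n$, defined over $k$, with the following property. If $a\in\Omega^M$ has entries algebraically independent over $k$, and $p$ is any configuration over $\Omega$, then the map $a'\mapsto j_p(\sigma_{a'}f)$ has surjective differential at $a$.
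\end{lem}

\begin{proof}
Choose $(4d^2+1)n$ vectors $v_j\in k^n$, any $n$ of which are linearly independent, and linear surjections $\ell_j:k^n\to k^{n-1}$ with kernels $kv_j$. Let $\tau_b$ be the composite of the shears $x\mapsto x+Q_j(\ell_j(x))v_j$. Here each $Q_j$ is the universal polynomial whose degree is the largest possible value of $\dim J_p$, and $b$ is the list of all their coefficients.

Let $g$ be an embedding over $\Omega$ and $p$ a configuration. The images of the differentials $dg_{p_i}$ and the lines spanned by the vectors $g(p_i)-g(p_{i'})$ are at most $4d^2$ proper subspaces of $\Omega^n$. At least $n$ of the $v_j$ lie in none of them. For such $j$, the map $\ell_jg$ separates the $p_i$ and is immersive at each of them. Its components therefore generate the algebra $J_p$, and $Q_j(\ell_jg)$ can have any prescribed jet. Hence the differential of $b\mapsto j_p(\tau_bg)$ at $0$ is surjective. It is then also surjective at every $b$ whose entries are algebraically independent over a field of definition of $g$ and $p$.

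Now take $r=2d^2+1$, $a=(b_1,\ldots,b_r)$ and $\sigma_a=\tau_{b_r}\cdots\tau_{b_1}$. The transcendence degree of $p$ over $k(b_1,\ldots,b_i)$ is at most $2d^2$ and does not increase with $i$, so there is a step $i$ at which it does not drop. The entries of $b_i$ are then algebraically independent over $k(b_1,\ldots,b_{i-1},p)$. Apply the previous paragraph to $g=\tau_{b_{i-1}}\cdots\tau_{b_1}f$. Since the remaining factors of $\sigma_a$ induce automorphisms of the variety $J_p^n=\A^n(J_p)$, varying $b_i$ alone already gives a surjective differential.
\end{proof}

\subsubsection*{Embeddings in general position}
\begin{notation}
\label{notation}
Write $R=k[z_1,\ldots,z_d]=k[f_1,\ldots,f_n]$, and set
\[
\begin{split}
\pi=(f_1,\ldots,f_{n-1}):\A^d\to\A^{n-1},\qquad &A=k[f_1,\ldots,f_{n-1}],\\
\rho=(z_1,\ldots,z_{d-2}):\A^d\to\A^{d-2},\qquad &P=k[z_1,\ldots,z_{d-2}].
\end{split}
\]
Let $\fc$ be the conductor of $A$, that is, the largest ideal of $R$ contained in $A$, and let $D=\Spec R/\fc$. The map $\rho$ is linear, and its kernel is a plane.
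\end{notation}

\begin{defn}
The embedding $f$ is \emph{in general position} if the following conditions hold for every algebraically closed field $\Omega\supset k$.
\begin{itemize}
\item[(G1)] $R$ is finite over $A$, and $R/\fc$ is finite over $P$.
\item[(G2)] Let $1\leq\ell\leq d$, and let $p_i,q_i$, for $i\in\mathbb Z/\ell$, be $2\ell$ distinct points of $\Omega^d$ with $\rho(p_{i-1})=\rho(q_i)$ and $\pi(q_i)=\pi(p_i)$. Then these points are algebraic over $k$.
\item[(G3)] Let $p_1,\ldots,p_r\in D(\Omega)$ be distinct points with the same image $x$ under $\pi$. Let $v_1,\ldots,v_r\in\ker\rho\subset\Omega^d$, and let $\delta$ be a $k$-derivation of $\Omega$. If $\sum_i d\pi_{p_i}(v_i)=\delta(x)$, then all the $v_i$ vanish.
\end{itemize}
\end{defn}

Derivations are applied to points coordinatewise.

\begin{prop}
\label{prop:general}
Over some finitely generated, purely transcendental extension of $k$, the embedding $f$ is equivalent to one in general position.
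\end{prop}

\begin{proof}
Let $k_0$ be obtained from $k$ by adjoining the entries of generic matrices $\alpha\in GL_n$ and $\beta\in GL_d$. Let $k_1=k_0(a)$, where $a$ is the generic point of the parameter space in Lemma \ref{lem:jets}. Replace $f$ by $\alpha\sigma_af\beta$. We verify the three conditions over $k_1$.

We use the following count. Suppose each point of a $k_0$-variety $X$ determines a configuration $p$ and $s$ linearly independent linear forms on $J_p$, whose values on any polynomial are regular functions on $X$. Let $X'\subset X_{k_1}$ be the locus where these forms annihilate $f_1,\ldots,f_{n-1}$. Then
\begin{equation}
\label{eq:count}
\dim X'\leq\dim X-s(n-1)\leq\dim X-s(d+2),
\end{equation}
a negative bound meaning that $X'$ is empty. Indeed, $X'$ is the generic fiber over $\A^M$ of a subscheme of $\A^M\times X$. By Lemma \ref{lem:jets}, this subscheme is smooth over $X$ of relative dimension $M-s(n-1)$ at every point of $X'$.

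Apply \eqref{eq:count} to the form $\varphi\mapsto\varphi(p)-\varphi(q)$ on pairs of distinct points, and to the form $\varphi\mapsto d\varphi_p(v)$ on charts of the variety of tangent directions. We find that the points $p$ for which the scheme $\pi^{-1}\pi(p)$ is not a single reduced point form a set of dimension at most $d-2$. As $\alpha$ is generic, $\pi$ is finite, and Nakayama's lemma shows that this set is the support of $D$. As $\beta$ is generic over $k(\alpha,a)$, the map $\rho$ is a generic linear projection of $D$, so it is finite on $D$. This gives (G1).

The tuples in (G2) that satisfy the conditions involving $\rho$ form a variety of dimension $\ell(d+2)$. The conditions involving $\pi$ are given by $\ell$ independent forms. By \eqref{eq:count} there are finitely many solutions, which gives (G2).

Suppose (G3) fails. After discarding some of the points, we may assume $r\geq1$ and $v_i\neq0$ for all $i$. The count \eqref{eq:count} with $\dim X=d(d+1)$ and $s=d$ shows that no fiber of $\pi$ has $d+1$ points, so $r\leq d$.

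If $\delta(x)=0$, let $X$ parameterize the points $p_i$ and the nonzero vectors $v_i\in\ker\rho$, with one coordinate of $v_1$ normalized to $1$. Then $\dim X=r(d+2)-1$. The $r$ forms $\varphi(p_i)-\varphi(p_1)$, for $i\geq2$, and $\sum d\varphi_{p_i}(v_i)$ are independent. Thus $X'$ is empty, a contradiction.

If $\delta(x)\neq0$, then $\delta(p_i)\neq0$ for all $i$. Since $p_i$ is algebraic over $k_1(\rho(p_i))$ by (G1), it follows that $\delta(p_i)\notin\ker\rho$. So $\delta(p_i)$ and $v_i$ are linearly independent. Apply the $k_1$-algebra homomorphism $\exp(t\delta):\Omega\to\Omega[[t]]$. We obtain formal curves $p_i(t)$ and vectors $v_i(t)\in(\ker\rho)[[t]]$ with
\begin{equation}
\label{eq:curves}
\pi(p_i(t))=\pi(p_1(t)),\qquad\sum_id\pi_{p_i(t)}(v_i(t))=\frac{d}{dt}\pi(p_1(t)).
\end{equation}
After a change of the parameter $t$, and multiplication of the $v_i(t)$ by a common unit, one coordinate of $p_1(t)-p_1(0)$ equals $t$.

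Let $X$ parameterize curves $p_i(t)$ modulo $t^{N+1}$ and vectors $v_i(t)\in(\ker\rho)[[t]]$ modulo $t^N$ that are normalized in this way, with the $p_i(0)$ distinct and with $p_i'(0),v_i(0)$ linearly independent for each $i$. Then $\dim X=rd(N+1)+2rN-N$. Consider the coefficients of
\[
\varphi(p_i(t))-\varphi(p_1(t))\bmod t^{N+1}\quad(i\geq2),\qquad
\sum_id\varphi_{p_i(t)}(v_i(t))-\frac{d}{dt}\varphi(p_1(t))\bmod t^N.
\]
These are $s=rN+r-1$ linear forms in the $N$-jets of $\varphi$. They are independent: each map $(t,t')\mapsto p_i(t)+t'v_i(t)$ is immersive at the origin, so the truncations of all the $\varphi(p_i(t))$ and $d\varphi_{p_i(t)}(v_i(t))$ can be prescribed at will. Now \eqref{eq:count} gives
\[
\dim X'\leq rd(N+1)+2rN-N-(rN+r-1)(d+2)=d+2-2r-N<0.
\]
This contradicts \eqref{eq:curves}.
\end{proof}

\section{A common coordinate}
\label{s:common}
The aim of this section is Theorem \ref{thm:common}. Until its proof, $f$ is an embedding in general position with $d\geq2$, and we keep Notation \ref{notation}. A \emph{frame} is a pair $(y,\zeta)$ with $R=P[y,\zeta]$. Call an ideal $\fa\subset R$ \emph{solvable} if
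\[
f_n-\zeta\in A+\fa\quad\text{for some frame }(y,\zeta).
\]
The unit ideal is solvable, and we want to show that $\fc$ is. We argue by noetherian induction. So fix a proper ideal $\fa\supset\fc$ and put $e=\dim R/\fa$. By (G1), the ring $R/\fa$ is finite over both $A$ and $P$, and $e\leq d-2$. In each of three cases we find a strictly larger ideal whose solvability implies that of $\fa$.

\subsubsection*{Nilpotent elements}
The first case uses the decomposition of vector fields into shears, as in Anders\'en's work \cite{Andersen}.

\begin{lem}
\label{lem:base}
Let $b\in P$ satisfy $b^2\in\fa$. If $\fa+bR$ is solvable, then so is $\fa$.
\end{lem}

\begin{proof}
Choose a frame $(y,\zeta)$ and $r\in R$ with $f_n-\zeta-br\in A+\fa$. In characteristic $0$, the $i$-th powers of the forms $y+c\zeta$ with $c\in\mathbb Q$ span the binary forms of degree $i$. So $r=\sum_jr_j(y+c_j\zeta)$, where the $r_j$ are polynomials in one variable over $P$. The substitution
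\[
(y,\zeta)\longmapsto\bigl(y-c_jb\,r_j(y+c_j\zeta),\ \zeta+b\,r_j(y+c_j\zeta)\bigr)
\]
preserves $y+c_j\zeta$, and hence takes frames to frames. It does not change a frame modulo $b$. Performing these substitutions in succession gives a frame $(y',\zeta')$ with $\zeta'\equiv\zeta+br$ modulo $b^2$.
\end{proof}

\begin{lem}
\label{lem:fiber}
Suppose that $\fa\cap P$ is a radical ideal and that $R/\fa$ is non-reduced at some minimal prime of dimension $e$. Then $A+\fa$ contains an ideal of $R$ strictly larger than $\fa$.
\end{lem}

\begin{proof}
Put $O=R/\fa$. Let $\fn$ be its nilradical and $B\subset O$ the image of $A$. Let $\fr\subset B$ be the contraction of the given prime. It is enough to prove that $\fn_\fr\subset B_\fr$. For then $s\fn\subset B$ for some $s\in B\setminus\fr$, and $s\fn$ is a nonzero ideal of $O$.

Choose $\xi_1,\ldots,\xi_e\in B$ giving a transcendence basis of the residue field of $\fr$. Then $B_\fr\subset O_\fr$ are finite algebras over $\kappa=k(\xi_1,\ldots,\xi_e)$. Let $\Omega$ be an algebraic closure of $\kappa$, and extend scalars to $\Omega$. Let $B_x$ be a local factor of $B_\fr\otimes_\kappa\Omega$, and let $O_1,\ldots,O_r$ be the local factors of $O_\fr\otimes_\kappa\Omega$ lying over it. They correspond to distinct points $p_1,\ldots,p_r\in D(\Omega)$ with a common image $x$ under $\pi$. Write $\fm_x$ and $\fm_i$ for the maximal ideals. We must show that $\fm_x\to\prod\fm_i$ is onto. Since $\prod\fm_i$ is nilpotent and the image is closed under multiplication, it suffices to show this modulo $\prod\fm_i^2$. Dually, we must show that tangent vectors $w_i$ of the schemes $\Spec O_i$ with $\sum d\pi_{p_i}(w_i)=0$ all vanish.

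View $w_i$ as a $k$-derivation $O\to\Omega$ at $p_i$ that kills $\xi_1,\ldots,\xi_e$. The point $\rho(p_i)$ has transcendence degree $e$, so it lies over a generic point of the reduced scheme $\Spec P/(\fa\cap P)$. The restriction of $w_i$ to $P$ is therefore induced by a derivation of the field $k(\rho(p_i))$ with values in $\Omega$. This extends to a derivation $\delta_i$ of $\Omega$. Thus $w_i=\delta_i(p_i)+v_i$ with $v_i\in\ker\rho$, and
\[
\sum_id\pi_{p_i}(v_i)=-\Bigl(\sum_i\delta_i\Bigr)(x).
\]
By (G3) the $v_i$ vanish. Hence $\delta_i(\xi_j)=w_i(\xi_j)=0$ for all $j$, so $\delta_i=0$ and $w_i=0$.
\end{proof}

\subsubsection*{A uniform exponent}
In the remaining case the larger ideal must be chosen before the frame is known. The following lemma makes this possible.

\begin{lem}
\label{lem:uniform}
Let $U$ be a finitely generated $k$-algebra that is a domain of dimension $e$. There is an integer $\nu\geq1$, depending only on $U$, such that for all $\theta,\gamma_0,\ldots,\gamma_e\in U$ one has
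\[
\theta^\nu\in(\gamma_0+\lambda_0\theta,\ldots,\gamma_e+\lambda_e\theta)
\]
whenever $(\lambda_0,\ldots,\lambda_e)$ lies in a suitable dense open subset of $k^{e+1}$.
\end{lem}

\begin{proof}
We may assume $\theta\neq0$. The $e+1$ fractions $\gamma_j/\theta$ satisfy a nonzero polynomial $H$ over $k$. Suppose $H(-\lambda)\neq0$, and let $\fd$ be the ideal in the statement. Expand $H(X-\lambda)=\sum_{i=0}^sH_i(X)$ with $H_i$ homogeneous of degree $i$. The equation $\sum_iH_i(\gamma+\lambda\theta)\theta^{s-i}=0$ shows that $\theta$ is integral over $\fd$.

By Huneke's uniform Brian\c con--Skoda theorem \cite[Theorem 4.13]{Huneke}, a reduced algebra of finite type over a field admits an integer $\nu$ such that the integral closure of $\fd^\nu$ lies in $\fd$ for every ideal $\fd$. This $\nu$ has the required property.
\end{proof}

\subsubsection*{Alternating walks}
\begin{prop}
\label{prop:walks}
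Suppose that $R/\fa$ is reduced at every minimal prime of dimension $e$. There is an ideal $\fb\supsetneq\fa$ such that, for every frame $(y,\zeta)$, there exists $\lambda\in P$ with
\[
\fb\subset\fa+A+P[y+\lambda\zeta].
\]
\end{prop}

\begin{proof}
Write $\fa=\fa_1\cap\fa_2$, where $\fa_1$ is the intersection of the minimal primes $\fq$ of $\fa$ of dimension $e$, and all components of $V(\fa_2)$ have smaller dimension. Let $Q$ be the product of the residue fields of these primes $\fq$. The map $\fa_2\to Q$ has kernel $\fa$.

\medskip\noindent\emph{Step 1: walks.} Let $\Omega$ be an algebraically closed field of transcendence degree $e$ over $k$. In this proof a \emph{point} is a $k$-algebra homomorphism $p:R\to\Omega$ whose kernel is one of the $\fq$. We write $r(p)$ for the image of $r$. Two points are \emph{$A$-equivalent}, respectively \emph{$P$-equivalent}, if they agree on $A$, respectively on $P$. The equivalence classes are finite. A \emph{walk} of length $\ell$ is a sequence of points
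\[
(p_0,q_1,p_1,\ldots,q_\ell,p_\ell)
\]
in which $p_{i-1}$ and $q_i$ are distinct and $P$-equivalent, while $q_i$ and $p_i$ are distinct and $A$-equivalent.

We claim that in a walk of length $e+1$ the points $p_0,\ldots,p_e$ have pairwise distinct restrictions to $P$. There is nothing to prove if $e=0$. If $e\geq1$, consider the bipartite multigraph whose vertices are the classes of the two kinds and whose edges are the points. If $p_i$ and $p_j$ were $P$-equivalent with $i<j\leq e$, then the edges $q_{i+1},p_{i+1},\ldots,q_j,p_j$ would form a closed path in which consecutive edges are distinct. Such a path contains a cycle, here of length at most $2e$. By (G2) the edges of this cycle are algebraic over $k$. But every point has transcendence degree $e\geq1$, which proves the claim.

Fix a point $o$. Let $\mathcal T$ be the finite set of points joined to $o$ by a chain of at most $2e+2$ equivalences. Let $U\subset\Omega$ be the algebra generated by the rings $p(R)$ for $p\in\mathcal T$, and let $F$ be its fraction field. For $p\in\mathcal T$, the rings $p(R)$, $p(A)$ and $p(P)$ all have the same integral closure in $\Omega$, and this closure does not depend on $p$. So $U$ is finite over each of them.

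\medskip\noindent\emph{Step 2: traces.} A point $p\in\mathcal T$ makes $F$ a finite extension of one factor of $Q$. Let $\Tr_p:F\to Q$ be the trace map into that factor. It satisfies $\Tr_p(r(p)u)=r\Tr_p(u)$ for $r\in R$.

Let $C$ be $A$ or $P$. Let $\mathcal K$ be a $C$-equivalence class contained in $\mathcal T$, and let $v:C\to\Omega$ be the common restriction of its members. Let $\kappa$ be the residue field of $\ker v$, and let $Q_v$ be the product of the factors of $Q$ lying over $\ker v$. Then $\mathcal K$ is the set of all $\kappa$-homomorphisms $Q_v\to\Omega$, and each of them has image in $F$. Thus $Q_v\otimes_\kappa F=\prod_{\mathcal K}F$. Since traces commute with base change,
\[
\sum_{p\in\mathcal K}\Tr_p(u)=\Tr_{F/\kappa}(u)\in\kappa\subset Q_v\subset Q.
\]
The $C$-module $\Tr_{F/\kappa}(U)$ is finitely generated, so some $c\in C\setminus\ker v$ multiplies it into $C/\ker v$. For dimension reasons there is also an element $c'\in(C\cap\fa_2)\setminus\ker v$ that vanishes in all the factors of $Q$ outside $Q_v$. Let $\sigma\in U\setminus0$ be the product of the elements $v(cc')$ over all such classes, of both kinds. For each of these classes we then have
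\begin{equation}
\label{eq:trace}
\sum_{p\in\mathcal K}\Tr_p(\sigma u)\ \text{ lies in the image of }C\cap\fa_2,\quad\text{for all }u\in U.
\end{equation}

\medskip\noindent\emph{Step 3: propagation along walks.} Let $\eta\in R$ be arbitrary. Let $\mathcal N\subset Q$ be the image of
\[
(A\cap\fa_2)+\sum_{i\geq0}(P\cap\fa_2)\eta^i.
\]
For $p\in\mathcal T$ define an ideal of $U$ by
\[
I(p)=\{u\in U:\Tr_p(\sigma uU)\subset\mathcal N\}.
\]
If the $A$-class of $q$ is contained in $\mathcal T$, then \eqref{eq:trace} gives
\begin{equation}
\label{eq:A}
I(q)\supset\prod_{p'}I(p'),
\end{equation}
where $p'$ runs over the other members of that class. Empty products are equal to $U$. If the $P$-class $\mathcal K$ of $p$ is contained in $\mathcal T$, then
\begin{equation}
\label{eq:P}
I(p)\supset\prod_{q\in\mathcal K\setminus p}\bigl((\eta(p)-\eta(q))U+I(q)\bigr).
\end{equation}
To see this, take a subset $\mathcal S\subset\mathcal K\setminus p$ and an element $u\in U$ that lies in $I(q)$ for every $q\in\mathcal K\setminus p$ outside $\mathcal S$. Put $G(X)=u\prod_{q\in\mathcal S}(X-\eta(q))=\sum_iG_iX^i$. By \eqref{eq:trace},
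\[
\sum_{q\in\mathcal K}\Tr_q\bigl(\sigma G(\eta(q))\bigr)=\sum_i\eta^i\sum_{q\in\mathcal K}\Tr_q(\sigma G_i)\in\mathcal N.
\]
On the left, the terms with $q\in\mathcal S$ vanish, and the other terms with $q\neq p$ lie in $\mathcal N$. So the term with $q=p$ lies in $\mathcal N$. The same holds for every multiple of $u$, whence $G(\eta(p))\in I(p)$. Expanding the product in \eqref{eq:P} now proves that inclusion.

For a walk $w=(p_0,q_1,\ldots,p_\ell)$ in $\mathcal T$, let $\fd(w)\subset U$ be the ideal generated by the differences $\eta(p_{i-1})-\eta(q_i)$. Suppose $p$ is the end of a walk of length $e+1-\ell$ from $o$. Then $I(p)$ contains the product of the $\fd(w)$ over all walks $w$ of length $\ell$ from $p$. For $\ell=0$ this product is zero. The inductive step follows from \eqref{eq:A}, \eqref{eq:P} and the inclusion $\fd+\prod\fd_j\supset\prod(\fd+\fd_j)$. In particular, if $\mathcal W$ is the finite set of walks of length $e+1$ from $o$, then
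\begin{equation}
\label{eq:product}
I(o)\supset\prod_{w\in\mathcal W}\fd(w).
\end{equation}

\medskip\noindent\emph{Step 4: the choice of $\fb$.} Choose $g\in P$ taking different values at any two points of $\mathcal T$ that are not $P$-equivalent. For $w=(p_0,q_1,\ldots,p_{e+1})\in\mathcal W$, the Vandermonde determinant
\[
\mu_w=\det\bigl(g(p_i)^j\bigr)_{0\leq i,j\leq e}
\]
is nonzero by Step 1. For $0\leq i\leq e$, fix a nonzero element $\tau_{w,i}\in U$ of the form $r(p_i)-r(q_{i+1})$ with $r\in R$. With $\nu$ as in Lemma \ref{lem:uniform}, put
\[
\omega=\prod_{w\in\mathcal W}(\mu_w\tau_{w,0}\cdots\tau_{w,e})^\nu\in U\setminus0.
\]
Then $\mathcal M=\Tr_o(\sigma\omega U)$ is an $R$-submodule of $Q$, and it is nonzero because the trace of a separable extension is nonzero. Let $\fb$ be its inverse image in $\fa_2$. This is an ideal containing $\fa$, and no frame was used to define it.

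\medskip\noindent\emph{Step 5: the choice of $\lambda$.} Given a frame $(y,\zeta)$, take $\lambda=\sum_{j=0}^e\lambda_jg^j$ with $\lambda_j\in k$, and apply Step 3 to $\eta=y+\lambda\zeta$. For $w\in\mathcal W$, the ideal $\fd(w)$ is generated by the elements
\[
\alpha_i+\beta_i\sum_{j=0}^e\lambda_jg(p_i)^j\qquad(0\leq i\leq e),
\]
where $\alpha_i=y(p_i)-y(q_{i+1})$ and $\beta_i=\zeta(p_i)-\zeta(q_{i+1})$. Put $\theta=\mu_w\beta_0\cdots\beta_e$. By Cramer's rule, $\fd(w)$ contains elements $\gamma_j+\lambda_j\theta$ for $0\leq j\leq e$, with $\gamma_j\in U$ independent of $\lambda$. As $k$ is infinite and $\mathcal W$ is finite, Lemma \ref{lem:uniform} lets us choose $\lambda$ so that $\theta^\nu\in\fd(w)$ for every $w$.

Since $R=P[y,\zeta]$ and the points $p_i,q_{i+1}$ agree on $P$, we have $\tau_{w,i}\in(\alpha_i,\beta_i)\subset\fd(w)+\beta_iU$. Hence $\mu_w\tau_{w,0}\cdots\tau_{w,e}\in\fd(w)+\theta U$, and its $\nu$-th power lies in $\fd(w)$. By \eqref{eq:product} we obtain $\omega\in I(o)$, that is, $\mathcal M\subset\mathcal N$.

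Now $\mathcal N$ lies in the image of $\fa_2$ and $\mathcal M\neq0$, so $\fb\neq\fa$. Because $\fa_2\to Q$ has kernel $\fa$, the inclusion $\mathcal M\subset\mathcal N$ also gives $\fb\subset\fa+A+P[\eta]$.
\end{proof}

\subsubsection*{The induction}
\begin{thm}
\label{thm:common}
If $d\geq1$ and $n\geq d+3$, then every embedding $f:\A^d\to\A^n$ over $k$ is equivalent to one whose last component is $z_d$.
\end{thm}

\begin{proof}
If $d=1$, a general linear projection to $\A^{n-1}$ embeds the curve, because $n-1\geq3$. After a linear change of coordinates, $f_n-z_1$ is thus a polynomial in $f_1,\ldots,f_{n-1}$, and we subtract this polynomial from the last coordinate.

Let $d\geq2$. Automorphisms $\alpha,\beta$ that do the job over a rational function field over $k$ can be specialized, together with their inverses, to automorphisms over $k$. By Proposition \ref{prop:general} we may therefore assume that $f$ is in general position.

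Suppose $\fc$ is not solvable, and let $\fa$ be maximal among the non-solvable ideals containing $\fc$. By Lemma \ref{lem:base}, the ideal $\fa\cap P$ is radical. No larger ideal is contained in $A+\fa$, for its solvability would imply that of $\fa$. So Lemma \ref{lem:fiber} shows that Proposition \ref{prop:walks} applies. The resulting ideal $\fb$ is solvable, say $f_n-\zeta\in A+\fb$ for a frame $(y,\zeta)$. There are then $\lambda\in P$ and $G\in P[X]$ with
\[
f_n-\zeta-G(y+\lambda\zeta)\in A+\fa.
\]
But $(y+\lambda\zeta,\ \zeta+G(y+\lambda\zeta))$ is a frame, a contradiction.

Thus $\fc$ is solvable. As $\fc\subset A$, there are a frame $(y,\zeta)$ and a polynomial $a$ with $f_n-a(f_1,\ldots,f_{n-1})=\zeta$. Take $x_n-a(x_1,\ldots,x_{n-1})$ as the last coordinate of $\A^n$, and $(z_1,\ldots,z_{d-2},y,\zeta)$ as coordinates of $\A^d$.
\end{proof}

\section{Generators of coordinate ideals in Tate algebras}
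\label{s:tate}
This section proves two facts about matrices that we need in order to compare a generic rectification with a special one. Let $L$ be a complete discretely valued field, and write $L\langle x_1,\ldots,x_n\rangle$ for the Tate algebra of restricted power series. As usual, $E_r\subset SL_r$ is the subgroup generated by elementary matrices.

\subsubsection*{Elementary matrices}
We use the following theorems, valid for any commutative ring $S$ and any $r\geq3$.
\begin{itemize}
\item[(a)] (Rao \cite{Rao}.) A unimodular vector in $S[t]^r$ whose leading coefficients form a unimodular vector is $E_r(S[t])$-equivalent to that vector. In particular, a unimodular vector with a monic entry is $E_r(S[t])$-equivalent to $e_1$.
\item[(b)] (Suslin \cite[Corollary 5.7]{Suslin}.) A matrix in $GL_r(S[t])$ that becomes elementary after a monic polynomial is inverted lies in $E_r(S[t])$.
\end{itemize}
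These pass to Tate algebras by the standard argument with Weierstrass preparation.

\begin{lem}
\label{lem:tate}
Let $T$ be a Tate algebra over $L$. For every $r\geq1$, the group $GL_r(T)$ acts transitively on the unimodular vectors in $T^r$. If $r\geq3$, then $SL_r(T)=E_r(T)$.
\end{lem}

\begin{proof}
We may assume that $T\neq L$ and $r\geq2$. Let $v$ be unimodular; after an elementary operation, $v_1\neq0$. By the Weierstrass theorems \cite[\S5.2]{BGR}, after a change of variables we have $T=S\langle t\rangle$ and $v_1=\epsilon\omega$, where $\epsilon$ is a unit, $\omega\in S[t]$ is monic, and $S[t]/(\omega)=T/(\omega)$. Apply $\diag(\epsilon^{-1},\epsilon,1,\ldots,1)\in E_r(T)$, and then reduce the other entries modulo $\omega$. This turns $v$ into a unimodular vector over $S[t]$ with first entry $\omega$.

By (a), the group $E_r(T)$ is therefore transitive on unimodular vectors for $r\geq3$. Unimodular vectors of length $2$ can be completed over any ring, so the first assertion follows. Transitivity also reduces the second assertion to the inclusion $SL_2(T)\subset E_3(T)$.

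Given a matrix in $SL_2(T)$, normalize its first column as above, and complete this column to a matrix in $SL_2(S[t])$. The two matrices differ by an elementary factor. The second becomes elementary when $\omega$ is inverted, so it lies in $E_3(S[t])$ by (b).
\end{proof}

\subsubsection*{Systems of generators}
\begin{prop}
\label{prop:generators}
Let $T=L\langle z_1,\ldots,z_e,u_1,\ldots,u_c\rangle$. If the entries of $y\in T^c$ generate the ideal $(u_1,\ldots,u_c)$, then $y=\gamma u$ for some $\gamma\in GL_c(T)$.
\end{prop}

\begin{proof}
Put $T_j=L\langle z,u_1,\ldots,u_j\rangle$ and $I_j=(u_1,\ldots,u_j)\subset T_j$. We show by induction on $j\leq c$ that any $y\in T_j^c$ generating $I_j$ is $GL_c(T_j)$-equivalent to $(u_1,\ldots,u_j,0,\ldots,0)$. The case $j=0$ is trivial.

For $j\geq1$, write $t=u_j$ and $u'=(u_1,\ldots,u_{j-1})$. Applying the inductive hypothesis to $y$ modulo $t$, we may assume that
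\[
y=(u'+ta,\ tb),\qquad a\in T_j^{j-1},\quad b\in T_j^{c-j+1}.
\]
The vector $v=(u'+ta,b)$ is unimodular. Indeed, a maximal ideal $\fm$ containing its entries contains $I_j$, so $I_j/\fm I_j$ has dimension $j$. But the entries of $tb$ lie in $\fm I_j$, so this space would be spanned by the first $j-1$ entries of $y$.

By Lemma \ref{lem:tate} we can write $v=\gamma_1e_1$ with $\gamma_1\in GL_c(T_j)$. Denoting evaluation at $t=0$ by $(0)$, put $\gamma=\gamma_1\gamma_1(0)^{-1}$. Then $v=\gamma v(0)$ and $\gamma\equiv1$ modulo $t$. Let $\Delta$ be the diagonal matrix with $j-1$ entries $1$ followed by $c-j+1$ entries $t$. The congruence shows that $\Delta\gamma\Delta^{-1}$ has entries in $T_j$, and its determinant is the unit $\det\gamma$. Moreover
\[
y=\Delta v=(\Delta\gamma\Delta^{-1})\,(u',\ t\,b(0)).
\]
By subtracting multiples of the entries of $u'$, we may replace $b(0)$ by its image $b_0\in T_0^{c-j+1}$. This vector is unimodular because $v$ is. By Lemma \ref{lem:tate} it is equivalent to $e_1$, which completes the induction.
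\end{proof}

\section{Families over a line and stable rectification}
\label{s:patching}
We now patch rectifications over a principal ideal domain (Theorem \ref{thm:patching}) and deduce the main result (Theorem \ref{thm:main}). This is the only section in which variables are adjoined.

\subsubsection*{Residual coordinates}
The next lemma is an instance of the known principle that residual coordinates are stable coordinates; see \cite{Asanuma,BBE,KVZ}. We give a proof of the form we need.

\begin{lem}
\label{lem:residual}
Let $K$ be a domain, $h\in K\setminus0$ and $X=(X_1,\ldots,X_N)$. Suppose that $g\in K[X]^c$ is part of a coordinate system over $K_h$ and also over $K/h$. Then $g$ is part of a coordinate system of $K[X,Y]$, where $Y=(Y_1,\ldots,Y_N)$.
\end{lem}

\begin{proof}
Write $Y_*=(Y_1,\ldots,Y_c)$, and let $(g,q)$ be a coordinate system of $K_h[X]$. Let $\theta$ be the $K_h[Y]$-automorphism of $K_h[X,Y]$ that fixes $q$ and sends $g$ to $g+h^MY_*$. Each $\theta^{\pm1}(X_i)-X_i$ is $h^M$ times a polynomial whose denominators are bounded independently of $M$. We may therefore fix $M\geq1$ so large that $\theta$ restricts to an automorphism of $K[X,Y]$. It remains to show that $g+h^MY_*$ is part of a coordinate system.

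Extend $g$ to $\beta\in K[X]^N$ that is a coordinate system modulo $h$, and hence modulo $h^M$. Choose $\alpha\in K[X]^N$ with $\alpha\circ\beta\equiv\beta\circ\alpha\equiv\id$ modulo $h^M$. Then
\[
X'=\beta(X)+h^MY,\qquad Y'=\frac{X-\alpha(X')}{h^M}
\]
have entries in $K[X,Y]$. They form a coordinate system, because $X=\alpha(X')+h^MY'$ and $Y=\bigl(X'-\beta(\alpha(X')+h^MY')\bigr)/h^M$ are polynomials over $K$ in $X'$ and $Y'$. The first $c$ entries of $X'$ are $g+h^MY_*$.
\end{proof}

\subsubsection*{Patching}
Lemma \ref{lem:residual} requires a single system of equations that consists of coordinates in both fibers. For a hypersurface this is automatic. In higher codimension such a system has to be constructed, and this is the purpose of the next proof.

\begin{thm}
\label{thm:patching}
Let $K$ be a principal ideal domain and $h\in K$ a nonzero squarefree non-unit. Let $S=K[x_1,\ldots,x_n]$, and let $I\subset S$ be an ideal with $S/I$ flat over $K$. Suppose that the ideals generated by $I$ in $S_h$ and in $S/h$ are rectifiable of codimension $c\geq3$. Then $I$ generates a rectifiable ideal in the polynomial ring obtained by adjoining $3n$ variables to $S$.
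\end{thm}

\begin{proof}
Choose a coordinate system $(y,q)$ of $S_h$ with $IS_h=(y_1,\ldots,y_c)$. Choose $u\in I^c$ and $z\in S^{n-c}$ such that, modulo $h$, the tuple $(u,z)$ is a coordinate system and $u$ generates the image of $I$. Flatness gives $I\cap hS=hI$, so $I=(u)+hI$.

Let $\widehat K$ and $\widehat S$ be the $h$-adic completions. The ring $\widehat K$ is a finite product of complete discrete valuation rings. The natural map $\widehat K\langle z,u\rangle\to\widehat S$ is an isomorphism, since it is one modulo $h$ and both rings are complete and without $h$-torsion. By Nakayama's lemma, $I\widehat S=(u)$. So $T=\widehat S_h$ is a finite product of Tate algebras in the variables $z,u$, and $y$ generates the ideal $(u)$ of $T$. Proposition \ref{prop:generators} gives $\gamma\in GL_c(T)$ with $u=\gamma y$.

As Gauss norms are multiplicative, $\det\gamma=\eta\epsilon$ with $\eta\in K_h^\times$ and $\epsilon\in\widehat S^\times$. Replace $y_1$ by $\eta y_1$ and $u_1$ by $\epsilon^{-1}u_1\in\widehat S$. Modulo $h$, the element $\epsilon$ is a unit of a polynomial ring over the reduced ring $K/h$, hence a constant. So $(u,z)$ is still a coordinate system modulo $h$. We now have $u=\gamma y$ with $\gamma\in SL_c(T)$, and $\gamma$ is elementary by Lemma \ref{lem:tate}.

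The subring $S_h$ is dense in $T$. Approximating the elementary factors of $\gamma$, we find a matrix $\Gamma(x)\in E_c(S_h)$ with $\Gamma y-u\in h\widehat S^c$. The entries of $\Gamma y$ lie in $S_h\cap\widehat S=S$. They need not be coordinates over $K_h$, since $\Gamma$ may depend on $y$. To remedy this, adjoin variables $s=(s_1,\ldots,s_n)$ and put
\[
g=\Gamma(x+h^Ms)\,y(x).
\]
For large $M$, the entries of $g$ lie in $S[s]$, and $g\equiv\Gamma y\equiv u$ modulo $h$. Hence $(g,z,s)$ is a coordinate system over $K/h$. On the other hand, $(y,q,x+h^Ms)$ is a coordinate system of $S_h[s]$, and $g$ is obtained from $y$ by an invertible matrix involving only the last $n$ of these coordinates. Hence $(g,q,x+h^Ms)$ is a coordinate system over $K_h$.

The entries of $g$ generate $IS_h[s]$, and by flatness they lie in $IS[s]$. The finitely generated module $IS[s]/(g)$ is thus killed by a power of $h$. Multiplication by $h$ on this module is surjective, because $g$ generates the image of $IS[s]$ modulo $h$ and $IS[s]\cap hS[s]=hIS[s]$. So $IS[s]=(g)$. Lemma \ref{lem:residual} with $N=2n$ finishes the proof.
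\end{proof}

\subsubsection*{The stable embedding problem}
\begin{thm}
\label{thm:main}
Let $k$ be a field of characteristic $0$, and let $f:\A^d\to\A^n$ be an embedding over $k$ with $n\geq d+3$. Then $f\times\id_{\A^m}$ is rectifiable for every $m\geq(4^d-1)n$.
\end{thm}

\begin{proof}
We use induction on $d$, for all fields of characteristic $0$ at once. If $d=0$, a translation rectifies $f$.

Let $d\geq1$. By Theorem \ref{thm:common} and Lemma \ref{lem:ideal}, we may assume that $f_n=z_d$. Put $K=k[t]$, where $t$ stands for both $x_n$ and $z_d$. Then $f$ is an embedding $\A^{d-1}_K\to\A^{n-1}_K$ over $K$. Put $N=4^{d-1}(n-1)$, adjoin variables to obtain a polynomial ring $S$ in $N$ variables over $K$, and let $I\subset S$ be the ideal generated by the ideal of $f$. The quotient $S/I$ is a polynomial ring over $K$, so it is flat.

Over each residue field of $K$, including $k(t)$, the fiber of $f$ is an embedding $\A^{d-1}\to\A^{n-1}$ of codimension $c=n-d\geq3$. By induction, $I$ is rectifiable of codimension $c$ over each of these fields. Clearing denominators in the generic fiber, we find a nonconstant squarefree $h\in K$ such that $IS_h$ is rectifiable. Since $K/h$ is a finite product of residue fields of $K$, the image of $I$ in $S/h$ is rectifiable too.

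By Theorem \ref{thm:patching}, $I$ generates a rectifiable ideal in a polynomial ring in $4N$ variables over $K$. A coordinate system over $K$, together with $t$, is a coordinate system over $k$. By Lemma \ref{lem:ideal}, the embedding $f\times\id_{\A^m}$ is rectifiable for $m=4N-(n-1)=(4^d-1)(n-1)$, and hence for every larger $m$.
\end{proof}

\begin{rem}
We have made no attempt to optimize $m$. The proof of Theorem \ref{thm:patching} cannot give $m=0$, since Lemma \ref{lem:residual} needs variables that do not occur in $g$.
\end{rem}

\section{Complements and real knots}
\label{s:real}
We end by recording what Theorem \ref{thm:main} says about the complement of an embedding. Comparing this with the topology of real points shows that the hypothesis on the codimension is needed.

\begin{cor}
\label{cor:complement}
Let $Z\subset\A^n$ be a closed subvariety isomorphic to $\A^d$, of codimension $c\geq3$, over a field of characteristic $0$. For all large $m$ there is an isomorphism
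\[
(\A^n\setminus Z)\times\A^m\cong(\A^c\setminus0)\times\A^{d+m}.
\]
In particular, $\A^n\setminus Z$ is $\A^1$-weakly equivalent to $\A^c\setminus0$.
\end{cor}

\begin{proof}
Restrict an automorphism that rectifies $Z\times\A^m$ to the complement of $Z\times\A^m$.
\end{proof}

\begin{prop}
\label{prop:sharp}
For every $d\geq1$ there is an embedding $\A^d\to\A^{d+2}$ over $\mathbb R$ that is not stably rectifiable.
\end{prop}

\begin{proof}
This is the usual consequence of Shastri's construction \cite{Shastri}. The map
\[
\phi(t)=(t^3-3t,\ t^4-4t^2,\ t^5-10t)
\]
is an embedding $\A^1\to\A^3$ whose real points form a long trefoil knot. Take $f=\phi\times\id_{\A^{d-1}}$. For every $m$, the complement of the real points of the image of $f\times\id_{\A^m}$ has the trefoil group as its fundamental group. This group is not abelian, whereas the complement of a real linear subspace of codimension $2$ has fundamental group $\mathbb Z$.
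\end{proof}

\end{document}
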